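\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\jj}{\mathbf j}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ql}{q^{\rm lin}}

\numberwithin{equation}{section}

\begin{document}

\title[Singular points of the focusing DSII system]{Classification of the singular points of the focusing Davey-Stewartson II system}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Davey-Stewartson, blow-up, Dirac equation, exceptional point, partition, Hermite polynomial}

\begin{abstract}
We attach a partition $\lambda$ to every blow-up point of an $L^2$ solution of the focusing Davey-Stewartson II system. In self-similar variables, the mass density converges to point masses $\pi$ at the zeros of the Wronskian of Hermite polynomials defined by $\lambda$. Conversely, every finite set of space-time points, with arbitrary non-empty partitions, is the exact singular set of a solution with smooth compactly supported initial data.
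\end{abstract}

\maketitle

\section{Introduction}
Let $q_0\in L^2(\C)$. We study the focusing DSII system for $q=q(z,t)$, $\varphi=\varphi(z,t)$, $z=x+iy$, $t\ge0$:
\begin{equation}\label{ds}
iq_t+(\partial^2+\dbar^2)q+2(\varphi+\overline\varphi)q=0,\qquad \partial\varphi=\dbar|q|^2,\qquad q(z,0)=q_0(z).
\end{equation}
The functions $q(e^{-i\pi/4}z,2t)$, $i\varphi(e^{-i\pi/4}z,2t)$ solve the system in the form used in \cite{lv1,lv2}. The lump $(1+|z|^2)^{-1}$ is a stationary solution of (\ref{ds}), with mass $\int|q|^2=\pi$.

Ghidaglia and Saut \cite{gs} proved that (\ref{ds}), with $\varphi=\dbar\partial^{-1}|q|^2$, has a unique maximal solution
\[
q\in C([0,T^*);L^2)\cap L^4_{\rm loc}([0,T^*);L^4),
\]
and that its mass is conserved. We call it the {\it strong solution}. Ozawa \cite{oz} gave an example with $T^*<\infty$, in which one lump collapses. Further explicit singular solutions are due to Taimanov \cite{tai}. On numerical grounds, Klein and Stoilov \cite{ks} conjectured that blow-up is always the collapse of one lump if $q_0$ is smooth and $|q_0|$ has a single global maximum.

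Lakshtanov and Vainberg \cite{lv1} extended the inverse scattering method to large data in $W^{6,\infty}_{\rm comp}$. Their solution exists wherever a certain Fredholm operator is invertible. For the data $aq_0$, they showed that this is so for almost all $(z,t,a)$. In \cite{lv2} they proved, for analytic and rapidly decaying data, that the singular set is bounded in each strip $t\le T$ and that its time sections are real analytic varieties. These results do not say how the solution behaves near a singular point, or which singular sets occur.

Here we determine the behavior of the mass density at the self-similar scale for every blow-up solution in $L^2$. The possible behaviors are labelled by partitions. We also show that all of them occur for data in $C_0^\infty$, at any finite number of prescribed places and times.

The result has an algebraic prototype. The Grassmannian of the KP hierarchy is stratified by partitions, and the tau function on a stratum begins with a Schur function \cite{sw}. Zeros of Hermite Wronskians are also known to describe explicit higher-order lumps of the KP-I equation at large times \cite{yy}; for rational solutions of DSII see \cite{ms}. The sources of the individual tools are indicated where the tools are used.

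\section{The main result}
We identify the quaternion $\alpha+\beta\jj\in\HH$, $\alpha,\beta\in\C$, with the matrix $\left(\begin{smallmatrix}\alpha&\beta\\-\overline\beta&\overline\alpha\end{smallmatrix}\right)$. Thus $\jj\alpha=\overline\alpha\jj$ and $(\alpha+\beta\jj)^T=\alpha-\overline\beta\jj$. For a complex-valued $u\in L^2(\C)$, consider the Dirac operator
\[
\D_u=\dbar-u\jj=\begin{pmatrix}\dbar&-u\\ \overline u&\partial\end{pmatrix}
\]
on $\HH$-valued functions of $w\in\C$. It commutes with multiplication by quaternions on the right, and linear algebra over $\HH$ refers to this multiplication. Determinants are always complex determinants of the action on columns. Put $\langle\phi,\psi\rangle=\pi^{-1}\int\phi^T\psi\in\HH$. Then
\begin{equation}\label{dual}
\langle\phi,\D_u\psi\rangle=-\langle\D_{\overline u}\phi,\psi\rangle .
\end{equation}

As in \cite{nrt}, we let $\D_u$ act from $\cH=\dot H^{1/2}\subset L^4$ to $\cH'=\dot H^{-1/2}\supset L^{4/3}$. Let $G=\dbar^{-1}$ be the convolution with $1/(\pi w)$. By Lemma \ref{l31} below, $Gu\jj$ belongs to the Schatten class $\mathfrak S_3$. Hence $\D_u$ is Fredholm of index zero, and we can set
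\[
\tau[u]={\det}_3(I-Gu\jj),
\]
see \cite[Ch. 9]{simon}. The operator $Gu\jj$ commutes with an antilinear map whose square is $-I$. So its non-real eigenvalues come in conjugate pairs, its real eigenvalues have even multiplicity, and $\tau[u]\ge0$.

A {\it zero mode} of $u$ is a solution $\psi\in L^4$ of $\D_u\psi=0$; it lies in $\cH$ automatically. Non-trivial zero modes exist if and only if $\tau[u]=0$. We say that $\psi$ has {\it order} $a$ if
\[
N_\psi(R):=\int_{1<|w|<2}|\psi(Rw)|^2=R^{-2a-2+o(1)},\qquad R=2^n\to\infty .
\]
Let $d=\dim_\HH\ker\D_u=\dim_\HH\ker\D_{\overline u}$. Lemma \ref{l42} shows that the orders of the zero modes of $u$ are $d$ integers $a_1>\dots>a_d\ge0$. Let $b_1>\dots>b_d\ge0$ be those of $\overline u$. The {\it type} of $u$ is the partition with Frobenius coordinates
\[
\lambda=(a_1,\dots,a_d\,|\,b_1,\dots,b_d).
\]
This means that its diagram has $d$ diagonal boxes, and that the $j$th row and column, $j\le d$, have lengths $a_j+j$ and $b_j+j$. We write $|\lambda|$ for the number of boxes. If $d=0$, then $\lambda$ is empty.

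Define the Schur polynomials in two variables by
\[
e^{x_1w+x_2w^2}=\sum_n h_nw^n,\qquad S_\lambda(x_1,x_2)=\det(h_{\lambda_j-j+l}),\qquad S_\emptyset=1.
\]
They satisfy $S_\lambda(\rho x_1,\rho^2x_2)=\rho^{|\lambda|}S_\lambda(x_1,x_2)$ and $S_\lambda(1,0)>0$. The polynomial
\[
H_\lambda(x)=S_\lambda(x,-1/2)
\]
has degree $|\lambda|$. If $\lambda$ has $\ell$ rows, it is a constant multiple of the Wronskian of the Hermite polynomials ${\rm He}_{\lambda_j+\ell-j}$, $1\le j\le\ell$.

For $z\in\C$ and $t>0$, put
\[
u_{z,t}(w)=e^{i\Re(w-z)^2/(2t)}q_0(w),\qquad \tau(z,t)=\tau[u_{z,t}],\qquad \Sigma=\{(z,t):\tau(z,t)=0\}.
\]
The type of a point $(z,t)$ is the type of $u_{z,t}$. If $u$ has compact support and $\tau[u]\ne0$, we define $m[u],r[u]\in\C$ by
\begin{equation}\label{mr}
\mu=1+\D_u^{-1}(u\jj),\qquad m[u]+r[u]\jj=\langle1,u\jj\mu\rangle .
\end{equation}

\begin{theorem}\label{mthm}
Statements 1--3 below hold for every $q_0\in L^2(\C)$, and statement 4 is their converse.
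\begin{enumerate}
\item Each time section of $\Sigma$ is finite, and $T^*$ is the least time for which it is non-empty ($T^*=\infty$ if $\Sigma=\emptyset$). If $q_0$ has compact support, then
\begin{equation}\label{formula}
q=\frac1{2t}\,r[u_{z,t}],\qquad \varphi=\frac i{2t}\,\overline{\partial_z m[u_{z,t}]}
\end{equation}
is a real analytic solution of the differential equations (\ref{ds}) in $\{t>0\}\setminus\Sigma$. It equals the strong solution for $t<T^*$.

\item If $(z_0,t_0)$ has type $\lambda$, then there are constants $c(\varepsilon)>0$ such that, locally uniformly in $(\zeta,\sigma)\in\C\times\R$,
\begin{equation}\label{model}
\lim_{\varepsilon\to+0}\frac{\tau(z_0+\varepsilon\zeta,t_0+\varepsilon^2\sigma)}{c(\varepsilon)}=|S_\lambda(\zeta,i\sigma)|^2 .
\end{equation}

\item Let $t_0=T^*<\infty$, and let $(z_0,t_0)$ have type $\lambda$. Then, for each continuous $f$ with compact support,
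\begin{equation}\label{herm}
\lim_{t\uparrow t_0}\int_\C f\Big(\frac{z-z_0}{\sqrt{2i(t_0-t)}}\Big)|q(z,t)|^2dxdy=\pi\sum_{H_\lambda(\zeta)=0}f(\zeta),
\end{equation}
where zeros are counted with multiplicity. No other mass concentrates at $z_0$:
\begin{equation}\label{total}
\lim_{\delta\to0}\limsup_{t\uparrow t_0}\int_{|z-z_0|<\delta}|q(z,t)|^2dxdy=\pi|\lambda| .
\end{equation}
If $q_0$ has compact support, then the solution (\ref{formula}) satisfies both relations at every isolated point of $\Sigma$, as $t\to t_0$ from either side.

\item Let $(z_\nu,t_\nu)$, $1\le\nu\le N$, be distinct points with $t_\nu>0$, and let $\lambda^\nu$ be non-empty partitions. There is $q_0\in C_0^\infty(\C)$ for which $\Sigma$ consists exactly of these points, and $(z_\nu,t_\nu)$ has type $\lambda^\nu$.
\end{enumerate}
\end{theorem}

{\bf Remarks.} 1) For $\lambda=(1),(2),(1,1),(2,1),(2,2)$, the polynomial $H_\lambda$ is proportional to $x$, $x^2-1$, $x^2+1$, $x^3$, $x^4+3$. Thus type $(2)$ is a collision of two masses $\pi$ along $z-z_0\sim\pm\sqrt{2i(t_0-t)}$. The branch of the root is irrelevant, since $H_\lambda$ is even or odd.

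2) In statement 4 one can also require that $|q_0|$ have a single global maximum. So the conjecture of \cite{ks} fails as stated. This says nothing about the particular data computed there.

3) For the data $aq_0$, the functions (\ref{formula}) are meromorphic in $a$, by the analytic Fredholm theorem. Hence they continue the global small-data solution in $a$, which is how singular solutions are defined in \cite{lv2}. The relation of that continuation to the strong solution was left open there.

4) We do not describe $q$ at scales finer than $\sqrt{t_0-t}$. Nor do we know whether $\Sigma$ is finite for every compactly supported $q_0$.

The proof is organized as follows. Section \ref{s3} relates $\tau$ to the solution. In section \ref{s4} we reduce $\tau$ near a zero to the determinant of a $d\times d$ quaternionic matrix, and show that this matrix, suitably scaled, converges to the Giambelli matrix of $\lambda$. In section \ref{s5} we construct potentials of a given type. Section \ref{s6} combines these results.

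\section{Solution formula for general initial data}\label{s3}
For $k\in\C$ and $s\in\R$, let $\xi(w)=kw+sw^2$ and $\theta=\theta_{k,s}=\xi+\overline\xi$. Then
\begin{equation}\label{ks}
u_{z,t}=e^{i\Re z^2/(2t)}e^{i\theta}q_0,\qquad k=-\frac z{2t},\quad s=\frac1{4t}.
\end{equation}
We will repeatedly use the identity
\begin{equation}\label{gauge}
\D_{e^{i\theta}u}(e^{i\xi}\psi)=e^{i\xi}\D_u\psi,
\end{equation}
which holds for every entire $\xi$. With constant $\xi$, it shows that a constant phase factor in $u$ multiplies $r[u]$ by the same factor and does not change $\tau$, $m$ or the type. In this section $u=e^{i\theta}q_0$, and $\tau,m,r$ are functions of $(k,s)$.

\begin{lemma}\label{l31}
We have $\|Gv\jj\|_{\mathfrak S_3(\cH)}\le C\|v\|_2$. For fixed $q_0\in L^2$, $Gu\jj\to0$ in $\mathfrak S_3$ as $|k|+|s|\to\infty$. In particular, $\tau\to1$ and $\|\D_u^{-1}-G\|\to0$.
\end{lemma}
{\bf Proof.} Cwikel's theorem \cite{cw} bounds the weak $\mathfrak S_4$ norm of $f(w)g(-i\nabla)$ by $C\|f\|_4\|g\|_{L^{4,\infty}}$. Take $g(\eta)=|\eta|^{-1/2}$. Then multiplication by $|v|^{1/2}$ belongs to $\mathfrak S_6$ from $\cH$ to $L^2$ and from $L^2$ to $\cH'$, with norm at most $C\|v\|_2^{1/2}$. This gives the estimate. It also gives $Gu\jj=A_1e^{i\theta}A_2$ with fixed $A_1,A_2\in\mathfrak S_6$.

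For $f\in C_0^\infty$, the integral $\int e^{i\theta}f$ is $O(1/|s|)$ uniformly in $k$, and it is $O(1/|k|)$ for bounded $s$. So $e^{i\theta}\to0$ weakly-$*$ in $L^\infty$. Approximating $A_1,A_2$ by operators of finite rank completes the proof. \qed

The first two identities of the next lemma are the usual dressing relations, cf. \cite{sung,lv1}, with $q_0$ in the place of the scattering data. The third is a form of Perry's equation for the determinant \cite{perry}. Put $r_0=\pi^{-1}\int u$ and $m_0=-\pi^{-1}\int u\,\overline{Gu}$.

\begin{lemma}\label{l32}
Let $q_0\in L^2$ have compact support. Where $\tau\ne0$, the functions $\tau,m,r$ are real analytic, and
\begin{gather}
m_{\overline k}=-i|r|^2,\qquad -ir_s+r_{kk}+r_{\overline k\overline k}+4r\,\Re(im_k)=0,\label{dress}\\
(\log\tau)_{k\overline k}=|r|^2-|r_0|^2.\label{perry}
\end{gather}
\end{lemma}
{\bf Proof.} Analyticity holds because $u$ is an analytic function of $(k,s)$ with values in $L^2$ and with fixed support. For large $w$ we have $\mu=\alpha+\beta\jj$, where
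\[
\alpha=1+m/w+\dots,\qquad \beta=r/w+r_2/w^2+\dots .
\]
The columns of $e^{-i\xi}\mu$ are there
\[
\Psi_1=(e^{-i\xi}\alpha,\,-e^{i\overline\xi}\,\overline\beta)^T,\qquad \Psi_2=(e^{-i\xi}\beta,\ e^{i\overline\xi}\,\overline\alpha)^T .
\]
By (\ref{gauge}), they solve $\D_{q_0}\Psi=0$ in $\C$, and so do their derivatives in $k,\overline k,s$. Since $\tau\neq0$, a solution with ${\rm diag}(e^{i\xi},e^{-i\overline\xi})\Psi\to(c_1,c_2)^T$ at infinity equals $c_1\Psi_1+c_2\Psi_2$. With $L=i\partial_s+\partial_k^2-\partial_{\overline k}^2$, this gives
\[
\partial_{\overline k}\Psi_1=-i\overline r\Psi_2,\qquad \partial_k\Psi_2=-ir\Psi_1,\qquad L\Psi_2=-2ir_k\Psi_1-2i\overline{m_k}\Psi_2 .
\]
Compare the coefficients of $e^{-i\xi}/w$ in the first components:
\[
m_{\overline k}=-i|r|^2,\qquad ir_2=r_k+irm,\qquad Lr-2i(r_2)_k=-2ir_km-2i\overline{m_k}r .
\]
Eliminating $r_2$, we get (\ref{dress}).

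By approximation, it suffices to prove (\ref{perry}) for bounded $q_0$. Let $\mathcal O$ be a disk containing its support. The operator $B=Gu\jj$ has the same non-zero eigenvalues, with multiplicities, in $\cH$ and in $L^2(\mathcal O)$, and we work in the latter space. Let $W={\rm diag}(w,0)$, $e=(1,0)^T$ and $\Pi f=\pi^{-1}e\int e^Tf$. Then $\partial_k(u\jj)=i[W,u\jj]$ and $[W,G]=\Pi$. Hence $\partial_kB=i[W,B]-i\Pi u\jj$. The commutator does not contribute to
\[
\partial_k\log\tau=-{\rm tr}\big((I-B)^{-1}B^2\partial_kB\big).
\]
Since $(I-B)^{-1}B^2e=\mu e-e-Be$, we obtain $\partial_k\log\tau=i(m-m_0)$. Direct differentiation gives $(m_0)_{\overline k}=-i|r_0|^2$, and (\ref{perry}) follows. \qed

The solution of $iq_t+(\partial^2+\dbar^2)q=0$ with data $q_0$ is $\ql=gr_0$, where $g=(2t)^{-1}e^{i\Re z^2/(2t)}$. The function $q$ in (\ref{formula}) equals $gr$. Under the substitution (\ref{ks}),
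\[
(i\partial_t+\partial^2+\dbar^2)(gr)=\frac g{4t^2}(-ir_s+r_{kk}+r_{\overline k\overline k}),\qquad \varphi=\frac{\overline{im_k}}{4t^2}.
\]
So, for compactly supported $q_0$, the pair (\ref{formula}) solves the equations (\ref{ds}) outside $\Sigma$, and there
\begin{equation}\label{dens}
|q|^2=|\ql|^2+\partial\dbar\log\tau(z,t).
\end{equation}
The substitution is the pseudo-conformal transformation used in \cite{oz}. The same quadratic phase appears in Bukhgeim's method for inverse problems \cite{buk}, and it was linked to the linear flow in \cite{afr}.

Let $T_1$ be the infimum of $t$ on $\Sigma$. By Lemma \ref{l31}, $T_1>0$, and it is attained if $\Sigma\ne\emptyset$.

\begin{lemma}\label{l33}
Let $q_0\in L^2$. Then $T^*\ge T_1$, and the strong solution satisfies (\ref{dens}) in the sense of distributions for each $t\in(0,T_1)$. If $q_0$ has compact support, it is given by (\ref{formula}) for these $t$.
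\end{lemma}
{\bf Proof.} Fix $T<T_1$. By Lemma \ref{l31}, $\kappa(t)=\sup_k\|\D_u^{-1}-G\|$ is bounded on $(0,T]$ and tends to zero as $t\to0$.

First let $q_0\in C_0^\infty$, and define $q,\varphi$ by (\ref{formula}). Following an idea of \cite{nrt}, we bound $q$ by the linear solution. By (\ref{mr}) and Plancherel's theorem,
\[
|r-r_0|+|m-m_0|\le C\kappa\|u\|_{\cH'}^2=C'\kappa\int_\C\frac{|r_0(k',s)|^2}{|k-k'|},\qquad |m_0|\le C\|u\|_{\cH'}^2 .
\]
By the Hardy-Littlewood-Sobolev inequality, the $L^4$ norm in $k$ of the integral is at most $C\|r_0\|_2\|r_0\|_4$. Therefore
\begin{equation}\label{l4}
\|q(t)-\ql(t)\|_4\le C\kappa(t)\|q_0\|_2\|\ql(t)\|_4 .
\end{equation}
Also $m(\cdot,s)\in L^4$, so (\ref{dress}) gives $\varphi=\dbar\partial^{-1}|q|^2$. Test (\ref{perry}) against a cut-off function $\chi(k/R)$ and let $R\to\infty$. Since $\log\tau\to0$, we get $\|q(t)\|_2=\|q_0\|_2$. By (\ref{l4}), $q(t)\to q_0$ in $L^4$ as $t\to0$. Thus $q$ is weakly continuous in $L^2$ with constant norm, and so $q\in C([0,T];L^2)\cap L^4$. By uniqueness, it is the strong solution.

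In general, let $q_0^n\in C_0^\infty$ converge to $q_0$ in $L^2$. For large $n$, the functions $\kappa_n$ are uniformly bounded, and $\log\tau_n\to\log\tau$ uniformly for $t\le T$. By (\ref{l4}) and the Strichartz inequality, the solutions $q^n$ are bounded in $L^4(\C\times[0,T])$. Apply the Strichartz estimates to $q^n-q^l$ on a bounded number of subintervals on which both $L^4$ norms are small. This gives
\[
\|q^n-q^l\|_{C([0,T];L^2)\cap L^4}\le C\|q_0^n-q_0^l\|_2 .
\]
The limit is a strong solution on $[0,T]$, and (\ref{dens}) passes to the limit. If $q_0$ has compact support, we take $q_0^n$ supported in a fixed disk, and then (\ref{formula}) passes to the limit too. \qed

\section{Derivation of the local model}\label{s4}
In this section $u\in L^2$ is arbitrary. We will use the inequality
\begin{equation}\label{sob}
\|f\|_4\le C\|f\|_{\cH}\le C'\|\dbar f\|_{4/3},\qquad f\in L^4 .
\end{equation}
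The first two lemmas describe zero modes at infinity. Their orders correspond to the Weierstrass gap sequences of \cite{flpp}; see \cite{sch} for that theory with $L^2$ potentials. We give direct proofs by the standard Carleman and three-annuli arguments.

\begin{lemma}\label{l41}
If $\psi$ is a zero mode and $w^n\psi\in L^4$ for all $n\geq0$, then $\psi=0$.
\end{lemma}
{\bf Proof.} Otherwise, let $R_0\in(0,\infty]$ be the supremum of $|w|$ on the support of $\psi$. Choose $R<R'<R_0$ so that $\|u\|_{L^2(R<|w|<R_0)}$ is small. Let $\chi$ be smooth, with $\chi=0$ for $|w|<R$ and $\chi=1$ for $|w|>R'$. By (\ref{sob}),
\[
\|w^n\chi\psi\|_4\le\tfrac12\|w^n\chi\psi\|_4+C(R')^n,
\]
where $C$ does not depend on $n$. Letting $n\to\infty$, we find $\psi=0$ for $|w|>R'$, a contradiction. \qed

\begin{lemma}\label{l42}
The space $\ker\D_u$ has a basis $\psi_1,\dots,\psi_d$ over $\HH$ with integer orders $a_1>\dots>a_d\ge0$, and every non-trivial zero mode has one of these orders. There are quaternions $\alpha_j(R)\ne0$ such that
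\begin{equation}\label{down}
R^{1/2}\psi_j(Rw)\alpha_j(R)\to w^{-a_j-1}\quad\text{in }L^2_{\rm loc}(\C\setminus0),\qquad R=2^n\to\infty .
\end{equation}
\end{lemma}
{\bf Proof.} Let $\psi\ne0$ be a zero mode. The function $\psi(Rw)$ solves the Dirac equation with the potential $Ru(Rw)$, which tends to zero in $L^2(|w|>\delta)$ for each $\delta>0$. Apply (\ref{sob}) to its products with cut-off functions, and absorb the term with the potential. This has two consequences.

First, for large $R$,
\begin{equation}\label{tail}
\|\psi\|_{L^4(|w|>2R)}^2\le CRN_\psi(R).
\end{equation}
So $N_\psi(R)>0$, by Lemma \ref{l41}. Second, consider a sequence of rescaled zero modes, with $R\to\infty$, that is bounded in $L^2$ on an open annulus. It is locally bounded in $L^4$ and in $W^{1,4/3}$ there. Hence a subsequence converges in $L^2_{\rm loc}$ to a solution $f=\sum w^lc_l$, $c_l\in\HH$, of $\dbar f=0$. We have $N_f(R)=\sum p_lR^{2l}$, where $p_l$ is a positive multiple of $|c_l|^2$. Thus, for $\gamma>0$,
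\begin{equation}\label{three}
\gamma N_f(1)-2N_f(2)+\gamma^{-1}N_f(4)=\gamma^{-1}\sum p_l(\gamma-4^l)^2 .
\end{equation}

Put $\rho_n=N_\psi(2^{n+1})/N_\psi(2^n)$. Suppose that $\gamma$ is not an integer power of $4$. We claim that there is $n(\gamma)$, independent of $\psi$, such that
\begin{equation}\label{mono}
n\ge n(\gamma),\quad\rho_n\ge\gamma\quad\Longrightarrow\quad\rho_{n+1}>\gamma .
\end{equation}
Otherwise we would obtain a limit $f$ on $1<|w|<8$ with $N_f(2)=1$, $N_f(1)\le1/\gamma$ and $N_f(4)\le\gamma$. This contradicts (\ref{three}).

By (\ref{mono}), $\rho_n$ has a limit $\rho\in[0,\infty]$. H\"older's inequality gives $N_\psi(R)\le C/R$, so $\rho\le1/2$. By (\ref{tail}) and Lemma \ref{l41}, $\rho>0$. Therefore the functions $\psi(2^nw)N_\psi(2^n)^{-1/2}$ are precompact in $L^2_{\rm loc}(\C\setminus0)$, and their limits satisfy $N_f(2^l)=\rho^l$. Now (\ref{three}) with $\gamma=\rho$ shows that $\rho=4^{-a-1}$ for an integer $a\ge0$, and that each limit has the form $w^{-a-1}c$, $c\neq0$. So $\psi$ has order $a$. Relation (\ref{down}) holds for $\psi$ if $\alpha(R)^{-1}$ is the mean of $R^{1/2}w^{a+1}\psi(Rw)$ over $1<|w|<2$.

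The zero modes of order at least $a$, together with $0$, form a subspace $K_a$. Let $E$ be a complement of $K_{a+1}$ in $K_a$. It remains to prove that $\dim_\HH E\le1$. The convergence $\rho_n\to\rho=4^{-a-1}$ is uniform on the unit sphere of $E$. Indeed, for $\gamma>\rho$, (\ref{mono}) forces $\rho_n<\gamma$ whenever $n\ge n(\gamma)$. For $\gamma<\rho$, the open sets $\{\rho_n>\gamma\}$, $n\ge n(\gamma)$, increase and cover the sphere. Hence the description of the limits remains true when $\psi\in E\setminus0$ depends on $n$. If $\dim_\HH E\ge2$, we can choose $\psi$ for each $n$ so that the mean above vanishes. This contradicts $c\ne0$. \qed

The description of the limits also shows that the type is invariant under translations and under the scaling $u\mapsto Ru(R\,\cdot)$. The same is true of $\tau$.

We now reduce $\tau$ to a finite determinant, as was done for the lump in \cite{gk,perry}. Let $\psi_j$ and $\phi_l$ be the bases of Lemma \ref{l42} for $u$ and $\overline u$. Choose $f_j,g_j\in C_0^\infty(\C;\HH)$ with $\langle\phi_l,f_j\rangle=\langle g_l,\psi_j\rangle=\delta_{lj}$, and put $P=\sum f_j\langle g_j,\cdot\rangle$. By (\ref{dual}), $\D_u+P$ is injective, and hence invertible. For $v$ near $u$ in $L^2$, let
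\[
\cR_v=(\D_v+P)^{-1},\qquad F_{lj}[v]=\delta_{lj}-\langle g_l,\cR_vf_j\rangle .
\]
We have $G\D_v=G(\D_v+P)(I-\cR_vP)$. The determinant $\det_3$ is multiplicative up to the exponential of a trace that depends continuously on the factors. Therefore
\begin{equation}\label{red}
\tau[v]=\Gamma[v]\,|\det F[v]|,
\end{equation}
where $\Gamma$ is continuous and positive. Furthermore,
\begin{equation}\label{schur}
\D_v-\D_v\cR_v\D_v=P-P\cR_vP=\sum_{l,j}f_lF_{lj}[v]\langle g_j,\cdot\rangle .
\end{equation}

\begin{theorem}\label{t43}
Let $u\in L^2$ have type $\lambda$, and let $v_R(w)=e^{i\theta_{k,s}(w/R)}u(w)$. There are constants $C(R)>0$ such that
\[
\tau[v_R]/C(R)\to|S_\lambda(ik,is)|^2,\qquad R\to\infty,
\]
locally uniformly in $(k,s)\in\C\times\R$.
\end{theorem}
{\bf Proof.} All limits below are locally uniform in $(k,s)$. We have $v_R\to u$ in $L^2$, which settles the case $d=0$. By the homogeneity of $S_\lambda$, we may assume that $R=2^n$. Write $v=v_R$.

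Let $\chi,\widetilde\chi\in C_0^\infty$ be real, with $\chi=1$ in the unit disk, $\widetilde\chi$ supported in that disk, and $\widetilde\chi=1$ near $0$. Put
\[
\psi_j^R=(\chi e^{i\xi})(w/R)\,\psi_j,\qquad \phi_l^R=(\widetilde\chi e^{-i\xi})(w/R)\,\phi_l,
\]
\[
E_{lj}=\langle\phi_l^R,(\D_v-\D_v\cR_v\D_v)\psi_j^R\rangle .
\]
The matrices $\langle\phi_l^R,f_j\rangle$ and $\langle g_l,\psi_j^R\rangle$ tend to the identity. By (\ref{red}) and (\ref{schur}),
\begin{equation}\label{tauE}
\tau[v]=(\Gamma[u]+o(1))\,|\det E| .
\end{equation}
By (\ref{gauge}), $\D_v\psi_j^R=R^{-1}(e^{i\xi}\dbar\chi)(w/R)\psi_j$, and a similar formula holds for $\D_{\overline v}\phi_l^R$. In particular, $\D_v\psi_j^R$ vanishes on the support of $\phi_l^R$. So (\ref{dual}) gives
\[
E_{lj}=\langle\D_{\overline v}\phi_l^R,\cR_v\D_v\psi_j^R\rangle .
\]

Let $\alpha_j,\beta_l$ be the factors in (\ref{down}) for $\psi_j,\phi_l$, and write $a=a_j$, $b=b_l$. Up to errors that tend to zero in $L^{4/3}$,
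\[
\D_v\psi_j^R\alpha_j=R^{-3/2}f(w/R),\qquad \D_{\overline v}\phi_l^R\beta_l=R^{-3/2}\widetilde f(w/R),
\]
where $f=e^{i\xi}w^{-a-1}\dbar\chi$ and $\widetilde f=e^{-i\xi}w^{-b-1}\dbar\widetilde\chi$. The right-hand sides are bounded in $L^{4/3}$ and tend weakly to zero. Now $\cR_v\to\cR_u$ in norm, and $\cR_u-G:\cH'\to\cH$ is compact. Hence we may replace $\cR_v$ by $G$. After rescaling we get
\[
\beta_l^TE_{lj}\alpha_j\to\frac1\pi\int\widetilde f\,Gf .
\]

To evaluate this limit, write $e^{i\xi}=\sum h_nw^n$ and $e^{-i\xi}=\sum\widetilde h_nw^n$. The function $Gf$ equals $\chi e^{i\xi}w^{-a-1}$ minus its principal part at $0$, since this difference is smooth, decays, and has $\dbar$-derivative $f$. Thus $Gf=\sum_{n\ge0}h_{a+1+n}w^n$ in the unit disk. By the Cauchy-Green formula,
\[
\frac1\pi\int\widetilde f\,Gf=-\sum_{n=0}^bh_{a+1+n}\widetilde h_{b-n}=(-1)^{b+1}S_{(a|b)}(ik,is).
\]
The last equality is the formula for the Schur function of a hook. Giambelli's identity states that $S_\lambda=\det(S_{(a_j|b_l)})$; for both formulas see \cite[I.3, Example 9]{mac}. A matrix $A$ with entries in $\C\subset\HH$ acts on columns as $A\oplus\overline A$. Therefore
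\[
|\det E|\prod_j|\alpha_j|^2|\beta_j|^2\to|S_\lambda(ik,is)|^2 .
\]
Together with (\ref{tauE}), this proves the theorem. \qed

\section{Inverse problem for the type}\label{s5}
Let $v\in L^\infty$ be supported in a disk $\mathcal O$. A solution of $\D_v\psi=0$ in $\C$ with polynomial growth has, for large $w$, an expansion $\psi=\sum w^nc_n$ with $c_n\in\HH$. If $\psi\ne0$, then by Lemma \ref{l41} some $c_n\neq0$. The largest such $n$ is the {\it degree} of $\psi$. Let $\phi=\sum w^nc_n'$ be such a solution for another potential $\overline u$. Green's formula gives
\begin{equation}\label{green}
\sum_n(c'_{-n-1})^Tc_n=\langle\phi,(v-u)\jj\psi\rangle .
\end{equation}

With a partition $\lambda=(a_1,\dots,a_d|b_1,\dots,b_d)$ we associate the set
\[
M_\lambda=\{j-1-\lambda_j:j\ge1\}=\{-a_1-1,\dots,-a_d-1\}\cup\big(\{0,1,\dots\}\setminus\{b_1,\dots,b_d\}\big),
\]
see \cite[I.1]{mac}. We call $v$ {\it $\lambda$-regular} if no non-trivial solution of polynomial growth has $c_n=0$ for all $n\in M_\lambda$.

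\begin{lemma}\label{l51}
1) If $v$ is $\lambda$-regular and $n\in M_\lambda$, there is a unique solution of the form
\[
\psi_n[v]=w^n+\sum_{l\notin M_\lambda}w^lc_{ln}[v].
\]
The $\lambda$-regular potentials form an open set in $L^\infty(\mathcal O)$, on which the $c_{ln}$ are smooth. If a sequence $v_\nu$ converges weakly-$*$ to a $\lambda$-regular $v$, then $v_\nu$ is $\lambda$-regular for large $\nu$, and $c_{ln}[v_\nu]\to c_{ln}[v]$.

2) Let $c^\lambda[v]$ be the finite vector of those $c_{ln}[v]$ for which $l>n$. The following are equivalent: (i) $v$ has type $\lambda$; (ii) $v$ is $\lambda$-regular and $c^\lambda[v]=0$; (iii) the set of degrees is $M_\lambda$.

3) If $u$ has type $\lambda$, the differential of $c_{ln}$ at $u$ is $\dot v\mapsto\langle\phi_l,\dot v\jj\psi_n[u]\rangle$. Here $\phi_l$ solves $\D_{\overline u}\phi_l=0$ and has degree $-l-1$.
\end{lemma}
{\bf Proof.} 1) Prescribing $c_n$ for $n\in M_\lambda$ amounts to solving
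\[
\psi-G(v\jj\psi)-\sum_lw^{b_l}x_l=p,\qquad \langle w^{a_j},v\jj\psi\rangle=y_j
\]
for $(\psi,x)\in L^2(\mathcal O)\times\HH^d$, where the polynomial $p$ and the $y_j$ are given. Since $G$ is compact in $L^2(\mathcal O)$, this system is Fredholm of index zero. So it is invertible exactly when $v$ is $\lambda$-regular, and this gives the first two claims.

Let $v_\nu\to v$ weakly-$*$. By the compactness of $G$, each bounded sequence of solutions with convergent right-hand sides has a strongly convergent subsequence, and its limit solves the system for $v$. It follows that the inverses exist and are uniformly bounded for large $\nu$, and that the solutions converge. This gives the last claim.

2) Assume (i). A solution of negative degree is a zero mode, so its degree is some $-a_j-1$. No solution has degree $b_l$, by (\ref{green}) applied to a zero mode of $\overline v$ of order $b_l$. So all degrees lie in $M_\lambda$, which implies (ii). Under (ii), $\psi_n$ has degree $n$ and every solution of polynomial growth is a finite combination of the $\psi_n$. This gives (iii). Finally, (iii) implies (i), because the implications just proved apply to the actual type of $v$, and $M_\lambda$ determines $\lambda$.

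3) The potential $\overline u$ has type $(b|a)$, whose set is $\{-l-1:l\notin M_\lambda\}$. Take $\phi_l=\psi_{-l-1}[\overline u]$. Formula (\ref{green}) for $\phi_l$ and $\psi_n[v]$ has the left-hand side $c_{ln}[v]+{\rm const}$. Hence
\[
c_{ln}[v]-c_{ln}[u]=\langle\phi_l,(v-u)\jj\psi_n[v]\rangle ,
\]
and the claim follows. \qed

The next lemma shows that these differentials are independent. We call $b\in C_0^\infty(\C)$ a {\it marker} if $b\ge0$, $b\not\equiv0$ and $\|b^{1/2}Gb^{1/2}\|_{L^2\to L^2}<1$. The last condition holds when $\|b\|_2$ is small.

\begin{lemma}\label{l52}
Let $u\in C^\infty(\C)$ be real analytic in a connected open set $\Omega\neq\emptyset$. Let $\{\psi_\alpha\}$ and $\{\phi_\beta\}$ be finite families of solutions of $\D_u\psi=0$ and $\D_{\overline u}\phi=0$ in $\C$, each linearly independent over $\HH$ in $\Omega$. For a set $I$ of pairs $(\alpha,\beta)$, consider the real-linear map
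\[
\dot v\mapsto\big(\langle\phi_\beta,\dot v\jj\psi_\alpha\rangle\big)_{(\alpha,\beta)\in I}\in\HH^I .
\]

1) If $|\nabla^n\psi_\alpha||\phi_\beta|\to0$ at infinity for all $n\ge0$ and $(\alpha,\beta)\in I$, then it maps $C_0^\infty(\C)$ onto $\HH^I$.

2) Let $\Omega$ be the complement of finitely many disjoint closed disks. Suppose that $u=0$ in $\Omega$ and that $u$ is a marker on one of the disks. Then it maps $C_0^\infty(O)$ onto $\HH^I$ for every disk $O\subset\Omega$.
\end{lemma}
{\bf Proof.} Suppose that $\sum_I\Re\big(\langle\phi_\beta,\dot v\jj\psi_\alpha\rangle x_{\alpha\beta}\big)=0$ for all admissible $\dot v$. Put
\[
X(w,w')=\sum_I\psi_\alpha(w)x_{\alpha\beta}\phi_\beta(w')^T=X_1+X_2\jj .
\]
The assumption says that $X_2(w,w)=0$ in $\C$ in case 1, and in $O$ in case 2. It suffices to prove that $X=0$ in $\Omega\times\Omega$, since then all $x_{\alpha\beta}$ vanish. The Dirac equations give
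\begin{equation}\label{X}
\begin{aligned}
\dbar_wX_1&=-u(w)\overline{X_2},&\qquad\dbar_{w'}X_1&=\overline{u(w')}X_2,\\
\dbar_wX_2&=u(w)\overline{X_1},&\partial_{w'}X_2&=-u(w')X_1 .
\end{aligned}
\end{equation}

1) Let $\zeta=w-w'$. We prove by induction that, locally uniformly in $w'$,
\[
X_1=O(|\zeta|^n),\qquad X_2=O(|\zeta|^{n+1}).
\]
This holds for $n=0$. Assume it for some $n$. By the first line of (\ref{X}), both $\dbar_wX_1$ and $(\dbar_w+\dbar_{w'})X_1$ are $O(|\zeta|^{n+1})$. The first fact shows that the Taylor term of $X_1$ of degree $n$ in $(\zeta,\overline\zeta)$ has the form $f(w')\zeta^n$. The second shows that $f$ is entire. But $n!f=\partial_w^nX_1|_{w=w'}$ tends to zero at infinity. Hence $f=0$ and $X_1=O(|\zeta|^{n+1})$.

Now the second line of (\ref{X}) shows that the Taylor term of $X_2$ of degree $n+1$ is annihilated by $\dbar_\zeta$ and by $\partial_\zeta$. So it vanishes, and the induction is complete. Thus $X$ vanishes to infinite order on the diagonal. Being real analytic in $\Omega\times\Omega$, it vanishes there.

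2) In $\Omega\times\Omega$, the function $X_2$ is holomorphic in $w$ and in $\overline{w'}$. It vanishes for $w=w'\in O$, and so it vanishes identically. Fix $w'\in\Omega$. Let $U$ be a disk slightly larger than the one carrying the marker $b$. Then $X_2(\cdot,w')|_U$ has compact support in $U$. By (\ref{X}),
\[
X_2=G(b\overline{X_1})\ \text{ in }U,\qquad 0=\int_U\dbar_w(X_1X_2)=\int b\,(|X_1|^2-|X_2|^2).
\]
Since $\|b^{1/2}Gb^{1/2}\|<1$, these relations force $bX=0$. So $X(\cdot,w')$ is holomorphic in $\Omega\cup U$ and vanishes on an open set. Hence it vanishes in $\Omega$. \qed

\begin{lemma}\label{l53}
For every partition $\lambda$ there is a smooth family of $\lambda$-regular potentials $u(x)$, lying in a finite-dimensional subspace of $C_0^\infty(\C)$, such that $c^\lambda[u(x)]=x$ for all small $x$. In particular, $u(0)$ has type $\lambda$.
\end{lemma}
{\bf Proof.} Suppose that some $u\in C_0^\infty$ has type $\lambda$. For $l>n$, the solutions in Lemma \ref{l51} satisfy $|\nabla^j\psi_n||\phi_l|=O(|w|^{n-l-1})$. By part 1 of Lemma \ref{l52}, with $\Omega$ the exterior of a large disk, the differential of $c^\lambda$ is onto. The inverse function theorem then gives the family. So it suffices to realize each type.

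If $\lambda$ is realized, so is each partition obtained by removing one box. Indeed, removing a box replaces some $n\in M_\lambda$ by $n+1\notin M_\lambda$. Choose a small $x$ whose only non-zero component is $x_{n+1,n}$. For $u(x)$, the solution $\psi_n$ has degree $n+1$, and the other basic solutions keep their degrees. Now apply part 2 of Lemma \ref{l51}.

A diagram with $d$ diagonal boxes contains the $d\times d$ square. It therefore remains to find potentials in $C_0^\infty$ with arbitrarily large kernel. We start from $u=d/(1+|w|^2)$, which comes from the Dirac operator on the round sphere. For each $\eta\in\C$, direct differentiation shows that the column
\[
\frac{(\overline w+\eta)^{d-1}(1-\eta w)^{d-1}}{(1+|w|^2)^d}\begin{pmatrix}\overline w+\eta\\1-\eta w\end{pmatrix}
\]
lies in $\ker\D_u$. Its $2d$ coefficients in powers of $\eta$ are independent over $\C$, because their first components are non-zero and have different angular frequencies. So $\dim_\HH\ker\D_u\ge d$.

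Consider the matrix $F[v]$ of section \ref{s4} for this $u$, with the bases $\psi_j,\phi_l$ of zero modes used there. By (\ref{schur}),
\[
F_{lj}[v]=-\langle\phi_l,(v-u)\jj\psi_j\rangle+O(\|v-u\|_2^2).
\]
The zero modes and all their derivatives tend to zero at infinity, by elliptic regularity. By Lemma \ref{l52}, the differential of $F$ is onto, already on a finite-dimensional subspace of $C_0^\infty$. Take a function in $C_0^\infty$ close to $u$ in $L^2$. By the implicit function theorem, we can add to it an element of this subspace so that the sum $v$ satisfies $F[v]=0$. Then $\D_v\cR_vf_j=\sum_lf_lF_{lj}[v]=0$, so $v$ has at least $d$ independent zero modes. \qed

\section{Proof of Theorem \ref{mthm}}\label{s6}
{\bf Statement 2.} After a translation we may assume that $z_0=0$. Let $z=\varepsilon\zeta$, $t=t_0+\varepsilon^2\sigma$ and $R=2t_0/\varepsilon$. Up to a constant phase factor,
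\[
u_{z,t}(w)=e^{i\theta_{k,s}(w/R)}u_{0,t_0}(w),\qquad k=-\frac{t_0}t\zeta,\quad s=-\frac{t_0}t\sigma .
\]
By homogeneity, $|S_\lambda(-i\zeta,-i\sigma)|=|S_\lambda(\zeta,i\sigma)|$. So (\ref{model}) follows from Theorem \ref{t43}.

{\bf Statements 1 and 3.} Taking $\sigma=0$ and $|\zeta|=1$ in (\ref{model}), we see that each time section of $\Sigma$ is discrete. It is compact by Lemma \ref{l31}, and hence finite.

We first prove (\ref{herm}) and (\ref{total}) for $t_0=T_1<\infty$. Let $f\in C_0^\infty$ be constant near each zero of $S_\lambda(\cdot,-i/2)$, and let $t=t_0-\varepsilon^2/2$. By Lemma \ref{l33},
\begin{equation}\label{test}
\int f\Big(\frac{z-z_0}\varepsilon\Big)\big(|q|^2-|\ql|^2\big)=\int\partial\dbar f(\zeta)\,\log\frac{\tau(z_0+\varepsilon\zeta,t)}{c(\varepsilon)} .
\end{equation}
The contribution of $\ql$ tends to zero, because $\ql\in C(\R;L^2)$. On the support of $\partial\dbar f$ the logarithm converges uniformly, by (\ref{model}). Since $\partial\dbar\log|\zeta|^2=\pi\delta$, the limit of the right-hand side is $\pi\sum f(\zeta)$, summed over the zeros of $S_\lambda(\cdot,-i/2)$. These are the zeros of $H_\lambda$ multiplied by $e^{i\pi/4}$. As $|q|^2\ge0$, uniform approximation extends the result to all continuous $f$ with compact support. This is (\ref{herm}).

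Next let $0\le f\le1$, with $f=1$ in the unit disk. Identity (\ref{test}) holds for independent $\varepsilon$ and $t<t_0$. For small fixed $\varepsilon$, the function $\tau(z_0+\varepsilon\zeta,t_0)$ is positive on the support of $\partial\dbar f$. So we may let $t\uparrow t_0$, and then let $\varepsilon\to0$, using (\ref{model}) with $\sigma=0$. The limit is $\int\partial\dbar f\log|\zeta|^{2|\lambda|}=\pi|\lambda|$, which gives (\ref{total}).

Some point at time $T_1$ has non-empty type. By (\ref{total}), $q$ is not continuous in $L^2$ at $T_1$. Hence $T^*=T_1$. The assertions of statement 1 about (\ref{formula}) were proved in section \ref{s3}. Near an isolated point of $\Sigma$, identity (\ref{dens}) holds for all $t\ne t_0$, so the same argument applies there with $\sigma=\pm1/2$.

{\bf Statement 4.} Let $p_\nu=(k_\nu,s_\nu)$ correspond to $(z_\nu,t_\nu)$ under (\ref{ks}), and write $\theta_\nu=\theta_{p_\nu}$. We first create the required zeros of $\tau(p)=\tau[e^{i\theta_p}q_0]$, and then remove all the others.

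{\it Creating the zeros.} Let $u_\nu(x_\nu)$ be the families of Lemma \ref{l53} for $\lambda^\nu$, where $x=(x_1,\dots,x_N)$ ranges over a small closed ball. They are supported in one closed disk. Let $b$ be a marker supported in a second closed disk, disjoint from the first. Put
\[
q_0(w)=\frac1R\Big(b(w/R)+\sum_\nu e^{-i\theta_\nu(w)}u_\nu(x_\nu)(w/R)\Big).
\]
The potential $e^{i\theta_\nu}q_0$ has the same type as its rescaling
\[
V_\nu=u_\nu(x_\nu)+e^{i\theta_\nu(Rw)}b+\sum_{\nu'\ne\nu}e^{i(\theta_\nu-\theta_{\nu'})(Rw)}u_{\nu'}(x_{\nu'}).
\]
The points $p_\nu$ are distinct and non-zero. So all the exponentials here tend to zero weakly-$*$ as $R\to\infty$. By part 1 of Lemma \ref{l51} and the compactness of the ball, the continuous map $x\mapsto(c^{\lambda^\nu}[V_\nu])_\nu$ is defined for large $R$ and converges uniformly to the identity. By Brouwer's theorem, it has a zero when $R$ is large. Fix such $R$ and $x$. Then each $p_\nu$ has type $\lambda^\nu$.

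{\it Removing the other zeros on a compact set.} Call $q_0\in C_0^\infty$ {\it admissible} if it has the required types at the $p_\nu$ and satisfies the hypothesis of part 2 of Lemma \ref{l52} with some set $\Omega$. The function just constructed is admissible, since rescaling preserves markers. Let $K\subset(\C\times\R)\setminus\{p_1,\dots,p_N\}$ be compact, and let $O$ be a disk with $\overline O\subset\Omega$. We claim that there are arbitrarily small $v\in C_0^\infty(O)$ such that $q_0+v$ is admissible and its function $\tau$ has no zeros in $K$.

Let $p\in K$ be a zero for $q_0$, of type $\lambda=(a|b)$. For $(v,p')$ near $(0,p)$, the potential $e^{i\theta_{p'}}(q_0+v)$ is $\lambda$-regular. Its zero modes are combinations of the solutions $\psi_{-a_j-1}$. So a non-trivial zero mode exists if and only if the square quaternionic matrix
\[
A(v,p')=\big(c_{b_l,-a_j-1}[e^{i\theta_{p'}}(q_0+v)]\big)
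\]
is singular. Put $c(v)=(c^{\lambda^\nu}[e^{i\theta_\nu}(q_0+v)])_\nu$. By part 3 of Lemma \ref{l51}, each component of the differential of $v\mapsto(c(v),A(v,p))$ at $0$ has the form
\[
\langle\phi,e^{i\theta}\dot v\jj\psi\rangle=\langle e^{i\xi}\phi,\dot v\jj e^{-i\xi}\psi\rangle ,
\]
where $\xi$ corresponds to one of the points $p,p_1,\dots,p_N$. By (\ref{gauge}), $e^{-i\xi}\psi$ and $e^{i\xi}\phi$ solve the Dirac equations for $q_0$ and $\overline{q_0}$. Each of these two families is independent in $\Omega$. Indeed, functions with the same $\xi$ have different degrees, and along a generic ray the ratio of any two different factors $|e^{i\xi}|$ is exponentially large or small. By part 2 of Lemma \ref{l52}, the differential is onto.

Surjectivity persists for nearby $(v,p')$. By compactness, we can choose one finite-dimensional subspace $E\subset C_0^\infty(O)$ and finitely many neighborhoods $U$ covering the zeros in $K$ with the following two properties. The set $E_0=\{v\in E:c(v)=0\}$ is a manifold near $0$. The corresponding matrices $A$ are submersions on $E_0\times U$ for small $v$.

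Singular quaternionic matrices form a finite union of manifolds of real codimension at least $4$, whereas $\dim U=3$. So the set where $A$ is singular has dimension less than $\dim E_0$, and its projection to $E_0$ has measure zero. On the rest of $K$, the function $\tau$ remains positive for small $v$. Almost every small $v\in E_0$ therefore proves the claim. (If $q_0$ has no zeros in $K$, take $v=0$.)

{\it Exhaustion.} Let $K_1\subset K_2\subset\dots$ be compact sets whose union is the complement of $\{p_1,\dots,p_N\}$. Let $O_n$ be disks with disjoint closures, all lying in a compact part of the original set $\Omega$. Apply the claim successively to $(K_n,O_n)$. Choose the $n$th correction $v_n$ so small that $\|v_n\|_{C^n}\le2^{-n}\delta$, and that it changes $\tau$ on $K_{n-1}$ by a factor between $1-2^{-n}$ and $1+2^{-n}$.

Then $q_0+\sum v_n\in C_0^\infty$, and its function $\tau$ is positive on every $K_n$. If $\delta$ is small, the potential at $p_\nu$ remains $\lambda^\nu$-regular. The equation $c^{\lambda^\nu}=0$ passes to the limit, so the type at $p_\nu$ is still $\lambda^\nu$. This proves statement 4.

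For Remark 2, choose a narrow marker with a single maximum that exceeds $\sum_\nu\sup_x\|u_\nu(x_\nu)\|_\infty$, and take $\delta$ small. \qed

\end{document}
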